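\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{Ex}{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\tr}{\operatorname{tr}}

\title{Multicurve bases for symplectic character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Character variety, multiassociahedron, multicurve, Pfaffian, RSK correspondence. \ \ MSC 57K20, 14M35, 05E10}

\begin{document}

\begin{abstract}
Products of chords of a polygon, no $k+1$ of which cross pairwise, form a basis in the algebra of $\Sp(2k)$-invariants of a tuple of vectors. We carry this statement over to every compact oriented surface of negative Euler characteristic, closed or bordered. Namely, the coordinate ring of the $\Sp(2k,\C)$-character variety has a basis formed by the trace functions of the multicurves that have no $k+1$ pairwise crossing lifts to the universal cover. The mapping class group permutes this basis. Bases of curves or webs were known for $k=1,2$; our theorem holds in every rank. The proof has three parts. (1) A Pfaffian relation placed at a well-chosen crossing straightens any other multicurve. (2) For a bordered surface, contraction of edges of a fundamental polygon gives enough linear independence by counting. (3) Contraction of a boundary component, whose position is allowed to vary, gives the closed case.
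\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

We construct a linear basis in the algebra of regular functions on the moduli space of $\Sp(2k,\C)$-local systems over a surface. Its elements are products of traces along closed curves. The curves may intersect, but no $k+1$ of their lifts may cross pairwise. This extends both the basis of simple multicurves for $\mathrm{SL}(2)$ and the monomial basis attached to the multiassociahedron.

\subsection*{Multiassociahedron, \cite{Jon}, \cite{JW}}
Sets of diagonals of a convex $N$-gon with no $k+1$ pairwise crossing members form a simplicial complex. Up to cone points it is the \textit{multiassociahedron}; for $k=1$ it is dual to the associahedron.

It has the following algebraic meaning. Put a vector $v_a$ of the symplectic space $V=\C^{2k}$ at each vertex $a$ of the polygon. The algebra of invariants of these vectors is generated by the pairings $x_{ab}=\langle v_a,v_b\rangle$, one for each chord. The relations are generated by the Pfaffians of size $2k+2$. J.~Jonsson and V.~Welker \cite{JW} proved that, for a suitable term order, these Pfaffians are a Gr\"obner basis whose leading terms are the products of $k+1$ pairwise crossing chords. So the monomials with no such crossing are a basis of the algebra. M.~Rubey and B.~Westbury \cite{RW} give the version for invariant tensors. The idea of counting crossings on a surface in its universal cover appears in the work of V.~Pilaud and F.~Santos \cite{PS}.

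\subsection*{Bases for character varieties}
For $\mathrm{SL}(2)=\Sp(2)$, the trace functions of simple multicurves are a basis of the coordinate ring of the character variety, see \cite{Bul}, \cite{PrS}, \cite{CM}. Finding such a basis in higher rank, independent of any decomposition of the surface, is a long-standing problem that goes back to G.~Kuperberg \cite{Kup} and to V.~Fock and A.~Goncharov \cite{FG}.

In rank two it was solved by Kuperberg for the disc, and by A.~Sikora and B.~Westbury \cite{SW} for surfaces. For $\mathrm{SL}(4)$ a rotation-invariant web basis in the disc is constructed in \cite{GPPSS}. Cluster theory provides theta bases for decorated moduli spaces in any rank \cite{GHKK}, \cite{GS}. These are defined by scattering diagrams rather than by curves, and they need a puncture or a boundary. As far as we know, for a closed surface of genus at least two and a simple group of rank at least three, no basis permuted by the mapping class group was known.

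\subsection*{Diagonal complexes, \cite{GP}}
J.~Gordon and G.~Panina pass from the associahedron to a surface by cutting the surface into a polygon along an arrangement of diagonals. They then compare different surfaces by two forgetful maps. The first contracts a boundary edge, and its fibers are segments. The second contracts a boundary component to a point.

We make a similar passage to surfaces for the multiassociahedron, and our proof has analogues of both maps. For $k>1$ a fiber of the first map falls into several segments, and moving along these segments gives the equivalence relation on which our count is based. The second map takes us to closed surfaces. We use no theorem of \cite{GP}.

\subsection*{The RSK correspondence}
The Robinson--Schensted--Knuth correspondence is a standard tool for crossings in a polygon, see \cite{CDDSY}, \cite{Kra}. We use it together with the commuting row and column operators on integer matrices \cite{DK}, \cite{vL}. The facts we need are listed in Section \ref{SecEdges}.

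\subsection*{Main results}
The multicurves described above are called \textit{admissible} (Section \ref{SecDef}). We prove the following.
\begin{enumerate}
\item On a bordered surface, every other multicurve can be rewritten through admissible ones by Pfaffian relations (Section \ref{SecStraight}).
\item On a bordered surface, the admissible multicurves are linearly independent. Their number in each degree is a sum of tensor product multiplicities (Section \ref{SecEdges}).
\item The admissible multicurves are a basis for closed surfaces as well (Section \ref{SecClosed}).
\end{enumerate}
Together these statements solve the basis problem for the groups $\Sp(2k,\C)$ and all surfaces of negative Euler characteristic.

\section{Admissible multicurves and first examples}\label{SecDef}

Fix $k\geq 1$ and write $\Sp=\Sp(2k,\C)$. Let $F$ be a compact connected oriented surface with $\chi(F)<0$, and let $\pi$ be its fundamental group. Denote by $\OO(F)$ the algebra of $\Sp$-invariants in the coordinate ring of the scheme $\operatorname{Hom}(\pi,\Sp)$. For bordered $F$ this scheme is a power of $\Sp$. For closed $F$ it is reduced by \cite{HSS}, although we do not use this.

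A \textit{curve} is a non-trivial conjugacy class of $\pi$, taken up to inversion. A \textit{multicurve} is a finite, possibly empty, multiset of curves, called its \textit{components}. The set of multicurves is denoted by $\M(F)$, and their union by a dot. Thus $\C\M(F)$ is the polynomial ring on the set of curves. We agree that the trivial class stands for the scalar $-2k$. Define a ring homomorphism
$$f:\C\M(F)\rightarrow \OO(F),\qquad f(\gamma)(\rho)=-\tr\rho(\gamma),$$
and let $I(F)$ be its kernel.

We recall a theorem of C.~Procesi \cite{Pro}. The polynomial $\Sp$-invariants of several matrices are generated by the traces of words in these matrices and their adjoints. The equivariant polynomial maps to $\operatorname{End}(V)$ are combinations of such words with invariant coefficients. Since $\Sp$ is reductive, it follows that $f$ is onto.

Each curve is a power $\gamma^j$, $j\geq 1$, of a unique primitive curve $\gamma$. For a multicurve $E$, the exponents $j$ that occur with a given $\gamma$ form a partition $\nu_E(\gamma)$. If this partition is non-empty, the axes of $\gamma$ in the universal cover are called \textit{lines} of $E$. The \textit{weight} $j(y)$ of such a line $y$ is the largest part of $\nu_E(\gamma)$. (A generic representative of $\gamma^j$ has $j$ pairwise crossing lifts along each axis.) Distinct lines have no common endpoints at infinity. Two lines \textit{cross} if their endpoints alternate.

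\begin{definition}
A \textit{clique} of $E$ is a set of pairwise crossing lines of $E$. Its weight is the sum of the weights of its lines. The multicurve $E$ is \textit{admissible} if all its cliques have weight at most $k$.
\end{definition}

Admissibility depends only on the cyclic order at infinity, so it is preserved by homeomorphisms of $F$.

\begin{thm}\label{ThmMain}
The functions $f(E)$, where $E$ ranges over admissible multicurves, are a basis of $\OO(F)$. In particular, $\OO(F)$ is a permutation module for the mapping class group.
\end{thm}

\begin{Ex}
For $k=1$, admissible means that all components are primitive and no two lines cross. These are the simple multicurves.
\end{Ex}

\subsection*{Junctions}
A \textit{junction} $J$ of size $w$ is a graph with one vertex and $w$ oriented loops labeled by elements $g_1,\dots,g_w\in\pi$. A perfect matching $m$ of its $2w$ half-edges resolves the graph into closed paths. Reading the labels along them gives an element $D_m\in\C\M(F)$, which is a multicurve times a power of $-2k$. Set $R(J)=\sum_m D_m$. The next statement is the classical symplectic trace identity \cite{Pro}.

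\begin{prop}\label{PropPf}
If $w>k$, then $R(J)\in I(F)$.
\end{prop}

\begin{proof}
Put $X_i=\rho(g_i)+\rho(g_i)^{-1}$ and $X=\sum t_iX_i$. Each closed path can be read in two directions, so
$$f(R(J))=\sum_{\sigma\in S_w}\ \prod_{\text{cycles }(i_1\dots i_l)\text{ of }\sigma}\Big(-\frac12\tr X_{i_1}\cdots X_{i_l}\Big).$$
This is the coefficient of $t_1\cdots t_w$ in $\exp(-\frac12\sum_l \tr X^l/l)=\det(1-X)^{1/2}$. Let $\Omega$ be the matrix of the symplectic form. Then $\Omega X$ is skew, so the square root equals $\operatorname{Pf}(\Omega-\Omega X)/\operatorname{Pf}(\Omega)$. This is a polynomial of degree at most $k$.
\end{proof}

\begin{Ex}
Let $F$ be a one-holed torus with standard generators $a,b$, and let $k=2$. The junction with loops $a,a,b$ gives the relation
$$a^2\cdot b+a\cdot a\cdot b+2\,a\cdot(ab)+2\,a\cdot(ab^{-1})+2(a^2b)+2(a^2b^{-1})\in I(F).$$
The first term has a clique of weight $3$. The other five terms are admissible.
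\end{Ex}

\section{Straightening. Measuring lengths by walls}\label{SecStraight}

By a \textit{metric} on $F$ we mean a Riemannian metric of negative curvature such that the boundary is geodesic and the metric on the double is smooth. Let $\ell(E)$ be the total length of the closed geodesics representing the components of $E$. We write $D<E$ if either $\ell(D)<\ell(E)$, or the lengths are equal and $D$ has more components. Only finitely many multicurves have length below a given bound.

We say that $D$ \textit{refines} $E$ if each $\nu_D(\gamma)$ is obtained from $\nu_E(\gamma)$ by splitting parts. A proper refinement of $E$ runs along the same geodesics and is smaller than $E$.

\subsection*{Tame cliques}
We would like to place a junction at a clique. The difficulty is that the clique may overlap with its own translates. We therefore ask that they be ordered, as are the translates of a Birkhoff orbit in Aubry--Mather theory.

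Let $y$ be a line oriented from $y^-$ to $y^+$, and let $z,z'$ be lines crossing $y$. We write $z\preceq z'$ if $z=z'$, or if $z,z'$ are disjoint and $z'$ is closer to $y^+$. Two lines crossing $y$ are incomparable exactly when they cross each other.

For cliques $C,C'$ containing $y$, we write $C\leq_y C'$ if every line of $C\setminus y$ is $\preceq$ some line of $C'\setminus y$, and every line of $C'\setminus y$ is $\succeq$ some line of $C\setminus y$. This is a partial order.

\begin{definition}
A clique is \textit{tame} if any two of its translates that share a line $y$ are comparable for $\leq_y$.
\end{definition}

Let $C$ be a tame clique of $E$ of weight $w$. Let $E_C$ be the union of the curves $\gamma^{j(y)}$, one for each primitive $\gamma$ that has an axis $y$ in $C$. Then $E=E_C\cdot E'$ for some multicurve $E'$. We define a junction $J_C$ of size $w$.

If $C$ is a single axis of $\gamma$, take $w$ loops all labeled by $\gamma$.

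Otherwise $\pi$ acts freely on the translates of $C$, since a non-trivial element cannot preserve a finite set of two or more axes. The translates containing a given line $y$ form a chain, which consists of finitely many orbits of the stabilizer of $y$. So this chain is ordered like $\mathbb Z$. Let $\Gamma$ be the graph whose vertices are the translates of $C$, and in which any two translates consecutive along a line $y$ are joined by $j(y)$ edges. Put $J_C=\Gamma/\pi$.

A matching for $J_C$ decomposes $\Gamma$ into paths. Call a path \textit{straight} if it keeps to the edges of one line. There is a matching with only straight paths for which the $j(y)$ strands are permuted cyclically over each period. For this matching $D_m=E_C$.

Set $R(E,C)=R(J_C)\cdot E'$.

\begin{prop}\label{PropWalls}
Let $C$ be a tame clique of $E$. For every metric, $R(E,C)$ is a positive multiple of $E$ plus a combination of multicurves that are either shorter than $E$ or proper refinements of $E$.
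\end{prop}

\begin{proof}
We show that for each matching $m$, either $\ell(D_m)<\ell(E_C)$, or $D_m$ has no trivial components and refines $E_C$. This is clear if $C$ is a single line, so assume that $|C|\geq2$.

Let $\widehat F$ be the double of $F$, or $F$ itself if it is closed. We work in the universal cover of $\widehat F$. An open arc $B$ of the circle at infinity is bounded by a geodesic, its \textit{wall}. The Liouville measure on arcs is invariant and has full support. It is finite on the set of walls meeting a ball. With a suitable normalization, the arcs whose walls separate two points have measure equal to the distance between these points \cite{Ot}.

Say that a vertex of $\Gamma$ is \textit{inside} $B$ if one of its lines has both endpoints in $B$. For two vertices $v,v'$, let $d(v,v')$ be the measure of the set of arcs $B$ such that exactly one of $v,v'$ is inside $B$. If $v,v'$ are joined by an edge, we say that these arcs \textit{cut} the edge. The function $d$ is a $\pi$-invariant pseudometric, and it has three properties.

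\medskip
(a) \textit{Each arc $B$ cuts at most one edge of a straight path.}

Let the path follow $y$. If $B$ contains both endpoints of $y$, all its vertices are inside. If $B$ contains neither, it cannot contain both endpoints of a line crossing $y$, so no vertex is inside. Suppose $B$ contains only $y^+$. If $B$ contains both endpoints of a line $z$ crossing $y$, it contains both endpoints of every $z'\succeq z$. So once a vertex is inside, all later ones are. The case of $y^-$ is symmetric.

\medskip
(b) \textit{$\lim_n d(v,g^nv)/n=\ell(g)$ for every $g\in\pi$.}

Choose, equivariantly, a crossing point $x_v$ of two lines of $v$. A wall that misses a sufficiently large ball around $x_v$ crosses at most one of these two lines. For such a wall, $v$ is inside $B$ if and only if $x_v$ lies on the side of $B$. Hence $d(v,v')$ differs from the distance between $x_v$ and $x_{v'}$ by a bounded amount.

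\medskip
(c) \textit{Every edge has positive $d$-length.}

Let $v\leq_y v'$ be its ends, and pick $z'\in v'\setminus v$. Suppose $z'\preceq z$ for some $z\in v$. Then $z\preceq z''$ for some $z''\in v'$. As $v'$ is a clique, $z'=z''=z$, a contradiction. So all arcs slightly larger than the arc between the endpoints of $z'$ containing $y^+$ cut the edge.

\medskip
By (a), $d$ is additive along straight paths. By (b), the total $d$-length of the loops of $J_C$ is therefore $\ell(E_C)$. Also by (b), a closed path of $J_C$ representing $g$ has $d$-length at least $\ell(g)$. Thus $\ell(D_m)\leq\ell(E_C)$.

Suppose that equality holds. Then each closed path has $d$-length exactly $\ell(g)$, and (c) excludes trivial components. By subadditivity $d(v,g^nv)\geq n\ell(g)$, so $d$ is additive along each path of $m$ in $\Gamma$. Hence almost every arc cuts such a path at most once. This then holds for every arc: if $B$ cuts a path twice, so do all slightly smaller arcs.

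Now let $c$ be a closed geodesic of $\widehat F$, and let $B$ be an arc bounded by a lift of $c$. A path of $m$ is cut by $B$ exactly when its axis crosses this lift. Indeed, if the two geodesics are different, this follows from the description of $B$ in (b). If they coincide, being inside $B$ is periodic along the path, so the path is not cut.

Therefore the intersection number $i(D_m,c)$ is the number of pairs consisting of an edge of $\Gamma$ and a translate of $B$ that cuts it, counted modulo $\pi$. The same count gives $i(E_C,c)$. By a theorem of J.-P.~Otal \cite{Ot}, a geodesic current on a closed surface is determined by its intersection numbers with closed geodesics. Since $\widehat F$ retracts onto $F$, we conclude that $|\nu_{D_m}(\gamma)|=|\nu_{E_C}(\gamma)|$ for all primitive $\gamma$. Each $\nu_{E_C}(\gamma)$ has at most one part, so $D_m$ refines $E_C$.
\end{proof}

\subsection*{Existence of tame cliques}
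Let $F$ be bordered. Cut it into a single polygon $P$ along disjoint arcs $\alpha_1,\dots,\alpha_r$. The dual loops are free generators of $\pi$. Let $|E|$ be the total cyclically reduced word length of the components of $E$.

The translates of $P$, called \textit{tiles}, are the vertices of a tree, and each line is a geodesic of this tree. Crossing lines share a tile. By the Helly property of subtrees, all lines of a clique pass through a common tile. Only finitely many lines of $E$ pass through $P$.

\begin{prop}\label{PropTame}
Let $F$ be bordered and $E$ not admissible. Then $E$ has a tame clique $C$ of weight greater than $k$ such that every term of $R(E,C)$ has word length at most $|E|$.
\end{prop}

\begin{proof}
If some line has weight greater than $k$, take it for $C$. Assume from now on that there is no such line.

A free group has a total order invariant under multiplication on both sides \cite{CR}. Assign to each line the positive generator of its stabilizer. This gives a $\pi$-invariant total order on lines. Order the finite sets of lines as follows: of two sets, the larger is the one containing the largest element of their symmetric difference. Among the cliques of maximal weight that pass through $P$, let $C$ be the smallest. It has weight greater than $k$, and hence at least two lines.

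Suppose that $C$ and $C'=gC$, $g\neq1$, share a line $y$. Orient $y$ from $P$ to $gP$. We claim that $C\leq_yC'$.

The sets $A=C\setminus y$ and $A'=C'\setminus y$ are antichains of maximal weight for $\preceq$. Let $A_-$ and $A_+$ be the sets of minimal and of maximal elements of $A\cup A'$. They are antichains, their union is $A\cup A'$, and their intersection contains $A\cap A'$. Comparing weights, we see that both have maximal weight and that $A_-\cap A_+=A\cap A'$.

Let $S\subset A$ and $S'\subset A'$ consist of the lines that take part in a strict inequality $z'\prec z$ with $z\in A$, $z'\in A'$. Then
$$A_-=(A\setminus S)\cup S',\qquad A_+=(A'\setminus S')\cup S.$$
If $S$ is empty, so is $S'$. In this case $A=A_-$ and $A'=A_+$, which is the claim.

Otherwise, consider such a pair $z'\prec z$, and let $\alpha$ be a lifted arc separating $P$ from $gP$. If $z$ did not cross $\alpha$, it would lie on the side of $P$, which is the side of $y^-$. Then $z'$ would lie on that side too, although it passes through $gP$. So $z$ crosses every such $\alpha$, and by symmetry so does $z'$. Thus all lines of $S\cup S'$ pass through both $P$ and $gP$.

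It follows that $A_-\cup y$ is a clique of maximal weight through $P$, and $A_+\cup y$ is one through $gP$. By minimality of $C$, the largest line of $S\cup S'$ belongs to $S'$. By minimality of $gC$, it belongs to $S$. This contradiction proves the claim, so $C$ is tame.

The claim also shows that the translates $gC$ containing $y$ come in the same order as the tiles $gP$ along $y$. Hence the labels of the loops of $J_C$ have total word length $|E_C|$, and no resolution is longer.
\end{proof}

For each non-admissible $E$ on a bordered surface, fix such a clique and write $R_E=R(E,C)$. By Proposition \ref{PropPf}, $R_E\in I(F)$. By Proposition \ref{PropWalls}, it is a positive multiple of $E$ plus smaller terms, whatever the metric. Induction on the order gives:

\begin{thm}\label{ThmSpan}
On a bordered surface, each multicurve $E$ is congruent modulo $I(F)$ to a combination of admissible multicurves of word length at most $|E|$. \qed
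\end{thm}

\section{Contracting edges of the polygon}\label{SecEdges}

Let $V_\lambda$ be the irreducible representation of $\Sp$ labeled by a partition $\lambda$ with at most $k$ rows.

\begin{thm}\label{ThmBordered}
Theorem \ref{ThmMain} holds for bordered surfaces. The number of admissible multicurves of word length at most $n$ equals
$$d_n=\sum_{|\lambda^1|+\dots+|\lambda^r|\leq n}\dim\Big(\bigotimes_{i=1}^r V_{\lambda^i}\otimes V_{\lambda^i}\Big)^{\Sp}.$$
\end{thm}

The polynomials of degree at most $n$ on $\Sp$ are spanned by the matrix coefficients of the $V_\lambda$ with $|\lambda|\leq n$. So $d_n$ is the dimension of the space of invariants of degree at most $n$ on $\Sp^r$. By Procesi's theorem this space is spanned by the $f(E)$ with $|E|\leq n$. By Theorem \ref{ThmSpan}, the admissible ones suffice. It remains to show that \textit{there are at most $d_n$ of them}.

\subsection*{Diagrams}
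Take a convex polygon whose vertices are divided into $s$ \textit{blocks} of consecutive vertices, at least $k$ in each. A \textit{diagram} is a finite multiset of chords, each joining two different blocks, with no $k+1$ pairwise crossing. Chords with a common endpoint do not cross. Give each vertex $a$ a variable $t_a$, and let $\mathbf t_i$ be the set of variables of the $i$-th block. Write $s_\lambda$ for the Schur polynomial.

\begin{lemma}\label{LemCount}
$$\sum_{\text{diagrams}}\ \prod_a t_a^{\deg a}=\sum_{\lambda^1,\dots,\lambda^s}\dim\big(V_{\lambda^1}\otimes\dots\otimes V_{\lambda^s}\big)^{\Sp}\ s_{\lambda^1}(\mathbf t_1)\cdots s_{\lambda^s}(\mathbf t_s).$$
\end{lemma}

\begin{proof}
Call a chord \textit{inner} if its ends are in one block. In the algebra of invariants of the vectors $v_a$, consider the ideal generated by the inner chords.

Suppose an inner chord is one of $k+1$ pairwise crossing chords. Then its block contains at least $k+2$ of their $2k+2$ endpoints, so every term of the corresponding Pfaffian has an inner chord. Thus reduction by the Gr\"obner basis of \cite{JW} never removes all inner chords from a monomial. So the ideal is spanned by the basis monomials that contain an inner chord, and the diagrams are a basis of the quotient.

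On the other hand, the quotient of $\C[V^N]$ by all pairings of the $N$ vectors is $\bigoplus_\lambda V_\lambda\otimes S_\lambda(\C^N)$, where $S_\lambda$ is the Schur functor. This is Weyl's description of traceless tensors, see \cite[Ch.~10]{GW}. Apply it to each block and take invariants.
\end{proof}

\subsection*{Moves}
The chords leaving a block form a matrix of non-negative integers. Its rows are the vertices of the block in counterclockwise order. Its columns are the remaining vertices in clockwise order. Two of these chords cross exactly when their rows and their columns come in strictly opposite orders.

Let $a,a+1$ be neighbors in the block. Read the chords at $a$ and $a+1$ column by column, taking those at $a$ first within each column. We get a word in the letters $a$ and $a+1$. Pair the letters as brackets, with $a+1$ opening and $a$ closing. The unpaired letters form a word $a^p(a+1)^q$. A \textit{move} changes $p$ by one and keeps $p+q$ fixed; it shifts the end of one chord to the neighboring vertex.

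Moves do not change the result of contracting the edge between $a$ and $a+1$, and they divide each fiber of this contraction into segments. For $k=1$ there are no paired letters and the fiber is a single segment, as in \cite{GP}.

Moves on the columns of a matrix are defined by transposition. We use the following standard facts \cite{Ful}, \cite{DK}, \cite{vL}.

\begin{enumerate}
\item[(R1)] The RSK correspondence is a bijection between matrices and pairs of semistandard tableaux of a common \textit{shape}. One tableau is filled with row indices, the other with column indices. The number of rows of the shape is the largest number of pairwise crossing chords. The shape is unchanged by transposing the matrix or rotating it by a half-turn.
\item[(R2)] Row moves fix the tableau of column indices, and act on the tableau of row indices as the crystal operators. An orbit of shape $\lambda$ has generating function $s_\lambda$. It has a unique \textit{highest} element, in which no chord can be moved to a previous row, and the row sums of this element are the parts of $\lambda$. The same holds for columns. In particular, column moves commute with row moves and preserve the numbers $p,q$.
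\item[(R3)] On the submatrix given by an interval of columns, a row move acts either trivially or as the same row move. Which of the two happens, and the effect on the other columns, depend on the submatrix only through its numbers $p,q$.
\end{enumerate}
The last fact is immediate from the bracket rule. This rule is also symmetric under the half-turn. So the moves in two different blocks act on the matrix of chords joining them, when they act at all, as its row moves and column moves.

Call two diagrams \textit{equivalent} if they are connected by moves.

\begin{lemma}\label{LemClasses}
Moves take diagrams to diagrams. Each equivalence class is a product of orbits, one for each block, and has a unique diagram that is highest in every block. The number of classes with shapes $\lambda^1,\dots,\lambda^s$ is $\dim(V_{\lambda^1}\otimes\dots\otimes V_{\lambda^s})^{\Sp}$.
\end{lemma}

\begin{proof}
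Consider a move in some block, and a set of pairwise crossing chords. The chords of this set that avoid the block are not affected. The chords from the block that cross all of them are those ending in a certain interval of columns. By (R3) and (R2), the move preserves the shape of the corresponding submatrix. By (R1), there is a crossing set of the same size after the move. Since moves are reversible, the largest size of a crossing set is preserved.

By (R2) and (R3), moves in one block commute with moves in another and preserve their numbers $p,q$. So a class is a product of orbits, with generating function $\prod_i s_{\lambda^i}(\mathbf t_i)$. Now compare with Lemma \ref{LemCount}.
\end{proof}

An isolated vertex can be brought to the end of its block by moves, and a highest diagram uses only the first $k$ vertices of each block. Hence adding or deleting isolated vertices does not affect the classes, and we shall do so freely.

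Divide the blocks into two groups of consecutive blocks. For a diagram $T$, let $T_1$ be obtained by deleting the chords within the second group and declaring this group a single block. Define $T_2$ symmetrically.

\begin{lemma}\label{LemGlue}
The classes of $T_1$ and $T_2$ determine the class of $T$.
\end{lemma}

\begin{proof}
Let $Y$ be the matrix of chords joining the two groups. A move of $T$ in the first group is also a move of $T_1$. By (R3), it acts on $T_2$ either trivially or as a move in the merged block. The same holds with the groups exchanged. So we may assume that $T$ is highest.

Then $T_1$ is highest in all its blocks except the merged one. By Lemma \ref{LemClasses}, its class determines it up to moves in the merged block. These moves change neither the chords within the first group, nor the tableau of $Y$ filled with vertices of the first group. In the same way, the class of $T_2$ determines the chords within the second group and the other tableau of $Y$. By (R1), the two tableaux determine $Y$.
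\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmBordered}]
Orient each primitive curve once and for all. Let $E$ be admissible. Let $y$ be an axis of $\gamma$, and let $(\mu_1,\dots,\mu_j)$ be the partition conjugate to $\nu_E(\gamma)$, so that $j=j(y)$. Split each endpoint of $y$ into $j$ consecutive points, numbered counterclockwise. Replace $y$ by $j$ pairwise crossing chords, of which the $t$-th joins the two points numbered $t$ and has multiplicity $\mu_t$. We obtain a $\pi$-invariant system of chords with no $k+1$ pairwise crossing.

Let $U$ be a finite connected union of tiles. The chords that come from lines passing through $U$ form a diagram $T_U$. It has one block for each lifted arc on the boundary of $U$, consisting of the endpoints that lie beyond this arc.

Consider $T_P$. The two blocks corresponding to $\alpha_i$ have the same shape $\lambda^i$. Indeed, each of them is the shape of the matrix of all chords crossing a lift of $\alpha_i$. Moreover, $\sum_i|\lambda^i|=|E|$. By Lemma \ref{LemClasses}, for $|E|\leq n$ there are at most $d_n$ possible classes of $T_P$.

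We show that the class of $T_P$ determines $E$. By invariance and Lemma \ref{LemGlue}, it determines the class of every $T_U$. By (R2) and (R3), it then determines the shape of the matrix of chords joining any two given blocks of $T_U$.

Let $y$ be an axis of any primitive curve $\gamma$. Take for $U$ a long chain of tiles along $y$, and consider the two blocks containing the ends of $y$. If the chain is long enough, no line of $E$ other than $y$ joins them. The matrix is then antidiagonal with entries $\mu_1,\dots,\mu_j$, or zero if $y$ is not a line of $E$. Its shape is the partition conjugate to $\nu_E(\gamma)$. So all the partitions $\nu_E(\gamma)$ are determined.
\end{proof}

\textbf{Remark.} Let $F$ be bordered and $u\in I(F)$. Subtract multiples of the relations $R_E$ from $u$, starting with the largest non-admissible terms. What remains is a combination of admissible multicurves, so it is zero. Thus, for every metric,
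\begin{equation}\label{EqStd}
\text{$u$ is a combination of relations $R_E$ with $E$ not larger than all terms of $u$.}
\end{equation}
In other words, each $E$ that is used satisfies $E\not>D$ for a largest term $D$ of $u$.

\section{Contracting a boundary component}\label{SecClosed}

Let $F$ be closed, and fix a hyperbolic metric on it. We shall make a hole in $F$ and apply Theorem \ref{ThmBordered}. The hole may destroy a clique, so its position has to be chosen anew at each step.

\subsection*{Surfaces with holes}
Let $Q\subset F$ be a finite set, and let $\varepsilon$ be so small that the $\varepsilon$-discs $\Delta_p$, $p\in Q$, are embedded and disjoint. In polar coordinates on $\Delta_p$ the metric is $dt^2+\sinh^2t\,d\theta^2$. Replace $\sinh t$ by a smooth even function $\varphi$ such that $\varphi''>0$, $\varphi>\sinh$ on $[0,\varepsilon)$, and $\varphi=\sinh$ on $[\varepsilon,\infty)$. The point $p$ becomes a geodesic boundary circle. We obtain a bordered surface $F_Q$ with a metric in the sense of Section \ref{SecStraight}. We abbreviate $F_{\{p\}}$ to $F_p$.

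Contracting this circle gives a map $F_Q\to F_{Q\setminus p}$. It does not increase lengths, and it strictly shortens each closed geodesic that enters $\Delta_p$. It induces a homomorphism $\C\M(F_Q)\to\C\M(F_{Q\setminus p})$ that takes $I(F_Q)$ into $I(F_{Q\setminus p})$. Let $\iota$ denote the homomorphism to $\C\M(F)$ obtained by contracting all the circles.

\begin{lemma}\label{LemOnto}
$\iota(I(F_p))=I(F)$.
\end{lemma}

\begin{proof}
Let $h$ be the boundary loop. The representation scheme of $F$ is cut out in that of $F_p$ by the entries of $\rho(h)-1$. An invariant element of this ideal has the form $\tr\big(M(\rho(h)-1)\big)$ for a matrix $M$ of regular functions. By averaging, $M$ may be taken equivariant. Procesi's theorem then shows that the kernel of $\OO(F_p)\to\OO(F)$ is generated by the functions $\tr\rho(gh)-\tr\rho(g)$. These lie in $f(\ker\iota)$. Hence any preimage under $\iota$ of an element of $I(F)$ can be corrected by an element of $\ker\iota$ so as to lie in $I(F_p)$.
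\end{proof}

The \textit{hull} of a clique is the union of the bounded regions into which its geodesic lines cut the universal cover.

\begin{lemma}\label{LemHull}
The integral of the absolute curvature over a hull is less than $\pi$.\footnote{In this lemma and in Lemma \ref{LemRoom}, $\pi$ is the number.}
\end{lemma}

\begin{proof}
Let the clique have $n\geq 3$ lines, with endpoints $a_1,\dots,a_{2n}$ in cyclic order. Let $y_i$ go from $a_i$ to $a_{i+n}$, with indices modulo $2n$. Let $\Theta_i$ be the triangle with vertices $a_i$, $a_{i+1}$ and $y_i\cap y_{i+1}$. By the Gauss--Bonnet formula, its total absolute curvature is less than $\pi$. That of the ideal polygon with vertices $a_1,\dots,a_{2n}$ is $(2n-2)\pi$.

Take a generic point of this polygon, and record on which side of $y_1,\dots,y_{n+1}$ it lies. The number of changes in this sequence is odd, since $y_{n+1}$ is $y_1$ reversed. It equals the number of triangles $\Theta_i$ containing the point. The $2n$ sequences with one change belong to the $2n$ unbounded regions. So the triangles cover the polygon at least once and the hull at least three times. Twice the integral over the hull is therefore less than $2n\pi-(2n-2)\pi$.
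\end{proof}

\begin{lemma}\label{LemLift}
Let $C$ be a clique of a multicurve $E$ on $F_Q$. Suppose that $\Delta_q$, $q\notin Q$, misses the geodesics of $E$ and the projection of the hull of $C$. Let $E^*$ be the multicurve on $F_{Q\cup q}$ formed by the same geodesics. Then $C$ lifts to a clique $C^*$ of $E^*$ of the same weight. If $C$ is tame, so is $C^*$, and contraction at $q$ takes $R(E^*,C^*)$ to $R(E,C)$.
\end{lemma}

\begin{proof}
The union of the lines of $C$ and its hull is simply connected and misses the lifts of $\Delta_q$. So it lifts to the universal cover of $F_{Q\cup q}$, which gives $C^*$.

Let $y^*$ be a lift of a line $y$. The stabilizer of $y^*$ maps isomorphically onto that of $y$. Hence the translates of $C^*$ containing $y^*$ correspond bijectively to the translates of $C$ containing $y$. Their lines cross $y^*$ at the lifts of the corresponding points of $y$. Equal lines lift to equal lines, and disjoint lines lift to disjoint lines in the same order. So the relation $\leq_y$ is preserved, and $J_{C^*}$ maps to $J_C$.
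\end{proof}

\begin{lemma}\label{LemRoom}
Let $L>0$, and let $p_0\in F$ lie on no closed geodesic. There is a finite set $\mathcal P\ni p_0$ with the following properties for all small $\varepsilon$.
\begin{enumerate}
\item The discs $\Delta_p$, $p\in\mathcal P$, miss all closed geodesics of $F$ of length at most $L$.
\item For $i=1,2$, let $Q_i\subset\mathcal P$ have at most one point, let $E_i$ be a multicurve of length at most $L$ on $F_{Q_i}$, and let $C_i$ be a clique of $E_i$. Then some $q\in\mathcal P\setminus(Q_1\cup Q_2)$ satisfies the assumption of Lemma \ref{LemLift} for both.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z\subset F$ be the union of the geodesics of $E_1,E_2$ and the discs $\Delta_p$, $p\in Q_1\cup Q_2$. A geodesic that misses these discs is a closed geodesic of $F$. So the number of connected components of $Z$ is bounded in terms of $L$ and $F$. Hence there is $\delta>0$, depending only on $L$ and $F$, such that for $\varepsilon<\delta/2$ the $\delta$-neighborhood of $Z$ has area less than $\pi$.

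By Lemma \ref{LemHull}, the projections of the two hulls cover an area less than $2\pi$ outside $Z$. The area of $F$ is at least $4\pi$. So some point lies outside both projections and at distance more than $\delta$ from $Z$. The frontiers of the projections lie in $Z$, so the whole $\delta$-ball around this point misses them.

It suffices to take for $\mathcal P$ a $\delta/2$-dense finite set containing $p_0$, none of whose points lies on a closed geodesic.
\end{proof}

\begin{thm}
Theorem \ref{ThmMain} holds for closed surfaces.
\end{thm}

\begin{proof}
Let $u\in I(F)$ be a combination of admissible multicurves. Choose $p_0$ on no closed geodesic. By Lemma \ref{LemOnto}, $u=\iota(u_0)$ with $u_0\in I(F_{p_0})$. Represent the terms of $u_0$ by loops in $F\setminus p_0$, and let $L$ be any number exceeding their lengths. Take $\mathcal P$ from Lemma \ref{LemRoom}, and take $\varepsilon$ so small that these loops miss $\Delta_{p_0}$.

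All multicurves below have length at most $L$. We compare multicurves on different surfaces by the same rule as before: first by length, then by the number of components. A multicurve $E$ on $F$ has a lift $E^p$ to each $F_p$, $p\in\mathcal P$, formed by the same geodesics. Any multicurve on $F_p$ that is not of this form enters $\Delta_p$, and is strictly shortened by contraction.

\medskip
\textbf{Step 1: relations on $F$.} Let $E$ be a non-admissible multicurve on $F$. By Lemmas \ref{LemRoom} and \ref{LemLift}, there is $p(E)\in\mathcal P$ such that $E^{p(E)}$ is not admissible. Put
$$r_E=\iota(R_{E^{p(E)}})\in I(F).$$
This is a positive multiple of $E$ plus smaller terms. Since $L$ may be arbitrarily large, the admissible multicurves span $\OO(F)$.

Let $W$ be the span of the $r_E$. Every non-zero element of $W$ has a non-admissible term. So it suffices to prove that $u\in W$. By \eqref{EqStd} applied to $u_0$, this follows from the next claim.

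\medskip
\textit{For every $p\in\mathcal P$ and every non-admissible multicurve $D$ on $F_p$, we have $\iota(R_D)\in W$.}

\medskip
There are finitely many pairs $(p,D)$, and we use induction on $D$. By \eqref{EqStd}, the induction hypothesis says the following:
\begin{equation}\label{EqInd}
\text{if $u'\in I(F_q)$, $q\in\mathcal P$, has only terms smaller than $D$, then $\iota(u')\in W$.}
\end{equation}

\medskip
\textbf{Step 2: moving the hole.} Let $R_D=R(D,C)$, and let $q\neq p$ satisfy the assumption of Lemma \ref{LemLift} for $D$ and $C$. Lift the relation to $R(D^*,C^*)$ on $F_{\{p,q\}}$, and then contract the circle at $p$. We get an element $u_1\in I(F_q)$ with $\iota(u_1)=\iota(R_D)$.

By Proposition \ref{PropWalls}, the terms of $R(D^*,C^*)$ are $D^*$ with a positive coefficient, proper refinements of $D^*$, and multicurves shorter than $D$. There are two cases.

\medskip
\textbf{Case 1: $D$ enters $\Delta_p$.} Choose $q$ by Lemma \ref{LemRoom}. The multicurve $D^*$ and all its refinements are strictly shortened by the contraction at $p$. So all terms of $u_1$ are shorter than $D$, and \eqref{EqInd} gives $\iota(R_D)\in W$.

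\medskip
\textbf{Case 2: $D=E^p$ for a multicurve $E$ on $F$.} Lines that cross in the cover of $F_p$ project to crossing lines, so $E$ is not admissible. By Lemma \ref{LemRoom}, we can choose one point $q$ that suits both $R_D$ and $R_{E^{p(E)}}$. Moving the hole to $q$ in both relations, we get $u_1,u_2\in I(F_q)$ with
$$\iota(u_1)=\iota(R_D),\qquad \iota(u_2)=r_E.$$
Each of $u_1,u_2$ is a positive multiple of $E^q$ plus smaller terms. For a suitable number $c$, the difference $u_1-cu_2$ therefore has only terms smaller than $D$. By \eqref{EqInd}, $\iota(R_D)-c\,r_E\in W$.

\medskip
This proves the claim, and so $u=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bul} D. Bullock, \textit{Rings of $SL_2(\mathbb C)$-characters and the Kauffman bracket skein module}, Comment. Math. Helv. 72 (1997).

\bibitem{CM} L. Charles, J. March\'e, \textit{Multicurves and regular functions on the representation variety of a surface in $SU(2)$}, Comment. Math. Helv. 87 (2012).

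\bibitem{CDDSY} W. Chen, E. Deng, R. Du, R. Stanley, C. Yan, \textit{Crossings and nestings of matchings and partitions}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{CR} A. Clay, D. Rolfsen, \textit{Ordered groups and topology}, AMS, 2016.

\bibitem{DK} V. Danilov, G. Koshevoy, \textit{Arrays and the combinatorics of Young tableaux}, Russian Math. Surveys 60 (2005).

\bibitem{FG} V. Fock, A. Goncharov, \textit{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem{Ful} W. Fulton, \textit{Young tableaux}, Cambridge University Press, 1997.

\bibitem{GPPSS} C. Gaetz, O. Pechenik, S. Pfannerer, J. Striker, J. Swanson, \textit{Rotation-invariant web bases from hourglass plabic graphs}, arXiv:2306.12501.

\bibitem{GS} A. Goncharov, L. Shen, \textit{Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.

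\bibitem{GW} R. Goodman, N. Wallach, \textit{Symmetry, representations, and invariants}, Springer, 2009.

\bibitem{GP} J. Gordon, G. Panina, \textit{Diagonal complexes}, arXiv:1701.01603.

\bibitem{GHKK} M. Gross, P. Hacking, S. Keel, M. Kontsevich, \textit{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018).

\bibitem{HSS} H.-C. Herbig, G. Schwarz, C. Seaton, \textit{When does the zero fiber of the moment map have rational singularities?}, Geom. Topol. 28 (2024).

\bibitem{Jon} J. Jonsson, \textit{Generalized triangulations and diagonal-free subsets of stack polyominoes}, J. Combin. Theory Ser. A 112 (2005).

\bibitem{JW} J. Jonsson, V. Welker, \textit{A spherical initial ideal for Pfaffians}, Illinois J. Math. 51 (2007).

\bibitem{Kra} C. Krattenthaler, \textit{Growth diagrams, and increasing and decreasing chains in fillings of Ferrers shapes}, Adv. Appl. Math. 37 (2006).

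\bibitem{Kup} G. Kuperberg, \textit{Spiders for rank 2 Lie algebras}, Comm. Math. Phys. 180 (1996).

\bibitem{vL} M. van Leeuwen, \textit{Double crystals of binary and integral matrices}, Electron. J. Combin. 13 (2006).

\bibitem{Ot} J.-P. Otal, \textit{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990).

\bibitem{PS} V. Pilaud, F. Santos, \textit{Multitriangulations as complexes of star polygons}, Discrete Comput. Geom. 41 (2009).

\bibitem{Pro} C. Procesi, \textit{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem{PrS} J. Przytycki, A. Sikora, \textit{On skein algebras and $Sl_2(\mathbb C)$-character varieties}, Topology 39 (2000).

\bibitem{RW} M. Rubey, B. Westbury, \textit{Combinatorics of symplectic invariant tensors}, Proceedings of FPSAC 2015.

\bibitem{SW} A. Sikora, B. Westbury, \textit{Confluence theory for graphs}, Algebr. Geom. Topol. 7 (2007).

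\end{thebibliography}

\end{document}
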